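\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Sq}{\mathcal{S}}
\newcommand{\Hs}{\mathcal{H}^s}
\newcommand{\lx}{\langle l,\xi\rangle}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}

\swapnumbers
\numberwithin{equation}{section}
\makeatletter
\let\c@equation\c@subsection
\makeatother
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\title[Riesz transforms in every codimension]{Riesz transforms and the geometry of non-homogeneous measures in every dimension and codimension}
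\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be a measure on $\R^d$ with $\mu(B(x,r))\leq Cr^s$, where $s\in(0,d)$ is arbitrary. It is shown that a single $s$-dimensional Riesz transform, of a fixed odd order, is bounded on $L^2(\mu)$ if and only if $\mu$ satisfies the Wolff energy condition (for non-integer $s$) or the Jones--Wolff energy condition (for integer $s$). The usual Riesz transform gives the same characterisation after almost every linear change of variables. In particular, if a compact set has finite $s$-dimensional measure and no rectifiable part, then almost all its linear images have zero Riesz capacity.
\end{abstract}

\maketitle

\section{Introduction}

Calder\'on--Zygmund theory does not need a doubling measure. For measures on $\R^d$ with $\mu(B(x,r))\leq Cr^s$, this was established by Nazarov, Treil and Volberg \cite{NTV} and Tolsa \cite{Tolsa:RBMO}, and the framework of Hyt\"onen \cite{Hyt} has carried the theory over to metric spaces \cite{HM}. One learns from it that an antisymmetric singular integral $T$ is bounded on $L^2(\mu)$ exactly when $T1$ lies in the space $\operatorname{RBMO}(\mu)$. One does not learn which measures have this property. Yet this is what the geometric applications require: the solution of the Painlev\'e problem \cite{Tolsa:Painleve} combines the non-homogeneous theory with a description of the good measures for the Cauchy kernel in terms of curvature.

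For the $s$-dimensional Riesz kernel $x/|x|^{s+1}$, the expected description is a Carleson condition on a positive quantity. This is the Wolff energy if $s$ is not an integer, and the Jones--Wolff energy, which measures the deviation of $\mu$ from $s$-planes, if it is. The first case is the conjecture which grew out of the work of Mateu, Prat and Verdera \cite{MPV}. The second is the non-homogeneous form of the problem of David and Semmes \cite{DS}. The curvature method of \cite{MMV} applies for $s\leq1$ \cite{AT,MPV}, but its pointwise positivity fails beyond this \cite{Farag}. A maximum principle is available for $s\geq d-1$. Following \cite{ENV,NToV}, it has led to the description for $d-1<s<d$ by Jaye, Nazarov, Reguera and Tolsa \cite{JNRT}, and for $s=d-1$ by D\k{a}browski and Tolsa \cite{DT}.

Two results are known to hold regardless of the codimension. A recent preprint \cite{OpenAI} solves the David--Semmes problem for Ahlfors regular measures, that is, in the homogeneous situation. For general measures, Jaye, Nazarov and Tolsa \cite{JNT} obtain the energy conditions from the boundedness of \emph{all} odd singular integrals. Their hypothesis allows the sign of the kernel to be chosen independently at each scale, and so it yields a square function estimate from the start. A dilation invariant kernel adds up the scales with the same sign, and the difficulty is to rule out cancellation between them.

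In this paper the energy conditions are characterised by one dilation invariant operator, for all $0<s<d$ and with no lower bound on the measure. The operator is the Riesz transform of order $N$, with kernel $x^{\otimes N}/|x|^{s+N}$, where $N$ is an odd number depending only on $s$ and $d$ (Theorem~\ref{thm:main}). For the usual Riesz transform, this gives a dichotomy. Either $\mu$ satisfies the energy condition, and the transform is bounded with respect to every linear image of $\mu$, or it does not, and the transform is unbounded with respect to almost every linear image (Theorem~\ref{thm:generic}). Thus both conjectures hold in generic position, and so does the analogue of Vitushkin's conjecture for sets of finite $s$-dimensional measure (Corollary~\ref{cor:capacity}). It is not proven here that the exceptional set of linear maps is always empty. That assertion is the original conjecture, which now becomes equivalent to the invariance of the boundedness of the Riesz transform under linear maps.

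Section~\ref{sec:energy} defines the energies and recalls what is needed about them. Section~\ref{sec:cone} bounds them by a square function, which Section~\ref{sec:polar} identifies with a whole range of negative Sobolev norms. Sections~\ref{sec:identity} and \ref{sec:poly} connect these norms with the Riesz transforms. The main results are stated and proven in Section~\ref{sec:main}.

The proof begins, like the curvature method, with a symmetrisation of a triple integral. Positivity is then sought for a quadratic form in two of the three points, rather than for the integrand. The form is diagonalised by the Mellin transform and spherical harmonics, as in the work of Maz'ya \cite{Mazya} and Eilertsen \cite{Eil} on weighted positivity. It is positive when $s$ is at most slightly larger than $3$. A singular angular weight, which imitates the slicing of a measure by random planes (cf.\ \cite[Chapter 10]{Mattila}), reduces every $s$ to this range. The last step removes the singularity, and the error is absorbed by a non-linear estimate which uses the positivity of $\mu$. The moment matrix in that estimate goes back to Mattila and Preiss \cite{MP}, and Proposition~\ref{prop:energy} is a relative of the main result of \cite{JNT}.

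\subsection{Notation}
Throughout, $d\geq2$, $0<s<d$ and $q:=d-s$. Measures are non-negative Borel measures on $\R^d$, balls are open, and $\|\mu\|:=\mu(\R^d)$. The image of $\mu$ under a map $A$ is $A_\#\mu$. Constants implicit in $\lesssim$ and $\eqsim$ depend only on $s$, $d$ and other fixed parameters, never on the measure. A function $0\leq\eta\in C_c^\infty(B(0,1))$ with integral one is fixed, and $\eta_\eps(x):=\eps^{-d}\eta(x/\eps)$. A measure is \emph{smooth} if it has a density in $C_c^\infty(\R^d)$.

\section{Kernels and energies}\label{sec:energy}

\begin{definition}
A measure $\mu$ has \emph{$s$-growth} with constant $C$ if $\mu(B(x,r))\leq Cr^s$ for all $x\in\R^d$ and $r>0$. A \emph{standard kernel} is an odd function $K\in C^2(\R^d\setminus\{0\})$, possibly vector-valued, with
\[
 \|K\|:=\max_{j=0,1,2}\sup_{x\neq0}|x|^{s+j}|\nabla^jK(x)|<\infty.
\]
Write $K_\eps\nu(x):=\int_{|x-y|>\eps}K(x-y)\ud\nu(y)$. The kernel is \emph{bounded on $L^2(\mu)$} if the operators $f\mapsto K_\eps(f\mu)$ are bounded there uniformly in $\eps>0$. For odd $N$, the \emph{Riesz kernel of order $N$} is
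\[
 R^N(x):=\frac{x^{\otimes N}}{|x|^{s+N}}.
\]
\end{definition}

For a smooth measure, $K\mu:=K*\mu$ converges absolutely. Note that $R^{N-2}$ is a contraction of the tensor $R^N$, so that $|R^{N-2}\mu|\lesssim|R^N\mu|$.

\begin{definition}
Let $\theta(x,r):=r^{-s}\mu(B(x,r))$. If $s\in\Z$, let also
\[
 \beta(x,r)^2:=\inf_L\frac1{r^s}\int_{B(x,r)}\Big(\frac{\operatorname{dist}(y,L)}{r}\Big)^2\ud\mu(y),
\]
where $L$ runs over the affine $s$-planes. The \emph{energy} of $\mu$ is
\[
 \E(\mu):=\int\!\!\int_0^\infty\theta(x,r)^2\frac{\ud r}{r}\ud\mu(x)\quad(s\notin\Z),\qquad
 \E(\mu):=\int\!\!\int_0^\infty\beta(x,r)^2\theta(x,r)\frac{\ud r}{r}\ud\mu(x)\quad(s\in\Z).
\]
The measure satisfies the \emph{energy condition} if $\E(\mu|_Q)\leq C\mu(Q)$ for all cubes $Q$.
\end{definition}

The following facts are known.

\begin{proposition}\label{prop:known}
Let $\mu$ be compactly supported and have $s$-growth with constant one.
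\begin{enumerate}
\item For every standard kernel, $\|K_\eps\mu\|_{L^2(\mu)}^2\lesssim\|K\|^2(\E(\mu)+\|\mu\|)$.
\item Let $\E(\mu)<\infty$. If $s\notin\Z$, the set $\{x:\limsup_{r\to0}\theta(x,r)>0\}$ is $\mu$-null. If $s\in\Z$, it is covered up to a $\mu$-null set by countably many Lipschitz images of $\R^s$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $s\in\Z$, part (1) is the main estimate of Girela-Sarri\'on \cite{Girela}; the stated dependence on $K$ follows from the uniform boundedness principle. Part (2) is a consequence of the corona decomposition of Azzam and Tolsa \cite{AT}, in the form given in \cite{Girela}. It splits a dyadic lattice into trees whose top cells $Q$ have densities $\theta_Q$ with $\sum_Q\theta_Q^2\mu(Q)\lesssim\E(\mu)+\|\mu\|$. Within a tree all densities are $O(\theta_Q)$, and almost all points which never leave the tree lie on a bi-Lipschitz image of $\R^s$. At almost every point which passes through infinitely many trees, $\theta(x,r)$ therefore tends to zero.

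For $s\notin\Z$, part (2) is immediate, and part (1) is the symmetrisation estimate of \cite{MPV}. Indeed, the truncation may be smoothed at the cost of a bounded error. If $a=|x-y|\leq b=|x-z|\leq|y-z|$, then the symmetrisation of $K(x-y)\cdot K(x-z)$ is $O(\|K\|^2(a^{1-s}b^{-s-1}+b^{-2s}))$. The integral of $a^{1-s}b^{-s-1}+b^{-2s}$ over such $y$ and $z$ is at most a constant times
\[
 \sum_{i\leq j}2^{i-j}\theta(x,2^i)\theta(x,2^j)\lesssim\int_0^\infty\theta(x,r)^2\frac{\ud r}{r}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:smoothing}
Let $\mu$ be as in Proposition~\ref{prop:known}. The smooth measures $\mu^\eps:=\mu*\eta_\eps$ have $s$-growth with constant one, and
\[
 \|K\mu^\eps\|_{L^2(\mu^\eps)}^2\lesssim\|K_\eps\mu\|_{L^2(\mu)}^2+\|K\|^2\|\mu\|,\qquad
 \E(\mu)\leq\liminf_{\eps\to0}\E(\mu^\eps).
\]
\end{lemma}

\begin{proof}
The growth is preserved by averaging translates. If $|x'-x|\leq\eps$, then
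\[
 |K*\eta_\eps(x'-y)-K(x-y)1_{|x-y|>\eps}|\lesssim\|K\|\,\eps(\eps+|x-y|)^{-s-1}.
\]
Hence $|K\mu^\eps(x')-K_\eps\mu(x)|\lesssim\|K\|$, which gives the first estimate. The numbers $\theta(x,r)$ and $\beta(x,r)$ are jointly lower semi-continuous in the centre and in the measure, with respect to weak convergence. (For $\beta$, use the compactness of the set of planes meeting a closed ball.) The second estimate follows from Fatou's lemma on writing $\int g\ud\mu^\eps=\iint g(x+\eps v)\eta(v)\ud v\ud\mu(x)$.
\end{proof}

\section{Deviation from a cone}\label{sec:cone}

Until Section~\ref{sec:main}, the measure $\mu$ is smooth. Write
\[
 \mu_{x,r}(\psi):=\frac1{r^s}\int\psi\Big(\frac{y-x}{r}\Big)\ud\mu(y),\qquad D\psi(v):=s\psi(v)+v\cdot\nabla\psi(v).
\]
Then $r\partial_r\mu_{x,r}(\psi)=-\mu_{x,r}(D\psi)$. This would vanish if $\mu$ were an $s$-dimensional cone with vertex $x$. Fix the integers $P:=d+3$ and $M:=2P+d+1$.

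\begin{definition}
Let $\Delta(x,r)$ be the supremum of $|\mu_{x,r}(D\psi)|$ over all $\psi\in C_c^\infty(B(0,8))$ with $\|\psi\|_{C^M}\leq1$. Set
\[
 \Sq(\mu):=\int\!\!\int_0^\infty\Delta(x,r)^2\frac{\ud r}{r}\ud\mu(x),\qquad
 \bar\Delta(x,r)^2:=\Delta(x,r)^2+\frac1{\mu(B(x,4r))}\int_{B(x,4r)}\Delta(y,r)^2\ud\mu(y),
\]
the latter for $x$ in the support of $\mu$.
\end{definition}

Since $\Delta(x,r)\leq C_\mu\min(r^q,r^{-s})$, the number $\Sq(\mu)$ is finite. Covering $B(x,r)$ by boundedly many balls of radius $r/2$, one finds that
\begin{equation}\label{eq:average}
 \int_{B(x,r)}\frac{\ud\mu(y)}{\mu(B(y,r))}\lesssim1,\qquad\text{and hence}\qquad
 \int\bar\Delta(x,r)^2\ud\mu(x)\lesssim\int\Delta(x,r)^2\ud\mu(x).
\end{equation}

Fix a radially non-increasing $\varphi\in C_c^\infty(B(0,4))$ which equals one on $B(0,3)$. Thus $\nabla\varphi(v)=-\varphi_1(v)v$ with a smooth $\varphi_1\geq0$. Define a smoothed density and a positive semi-definite matrix by
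\[
 \Theta(x,r):=\mu_{x,r}(\varphi),\qquad T(x,r):=\mu_{x,r}(\varphi_1(v)\,v\otimes v).
\]

\begin{lemma}\label{lem:moments}
With $\Theta$, $T$ and $\Delta$ evaluated at $(x,r)$, the following estimates hold.
\begin{enumerate}
\item $\Theta\lesssim\theta(x,r)+\Delta$ and $\theta(x,6r)\lesssim\Theta+\Delta$.
\item $|\tr T-s\Theta|+|r\partial_r\Theta|+|r\partial_rT|\lesssim\Delta$.
\item If $|w|\leq4$ and $\psi\in C_c^\infty(B(0,4))$, then
\[
 |\mu_{x,r}(w\cdot\nabla\psi)|\leq\|\psi\|_{C^M}(\Delta+\Delta(x+rw,r)).
\]
In particular, $|(\Theta I-T)w|\lesssim\Delta+\Delta(x+rw,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use $a^{-s}\varphi(\cdot/a)-\varphi=-D\int_1^at^{-s-1}\varphi(\cdot/t)\ud t$ with $a=1/4$ and $a=2$. Part (2) follows from the definitions, since $s\Theta-\tr T=\mu_{x,r}(D\varphi)$. Part (3) expresses the fact that a cone with two vertices is invariant under a translation:
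\[
 \mu_{x,r}(w\cdot\nabla\psi)=\mu_{x,r}(D\psi)-\mu_{x+rw,r}\big(D[\psi(\cdot+w)]\big).
\]
The last claim is the case $\psi(v)=v_i\varphi(v)$.
\end{proof}

\begin{proposition}\label{prop:energy}
There holds $\E(\mu)\lesssim\Sq(\mu)$.
\end{proposition}

\begin{proof}
By \eqref{eq:average}, it suffices to bound the integrand of $\E(\mu)$ by a constant times $\bar\Delta(x,r)^2$. Let $c>0$ be small. If $\bar\Delta\geq c\Theta$, this is clear from $\beta^2\leq\theta\leq\Theta$.

Otherwise $\theta(x,4r)\lesssim\Theta$, and Lemma~\ref{lem:moments}(3) gives
\begin{equation}\label{eq:plane}
 \mu_{x,r}\big(1_{B(0,4)}(v)\,|(\Theta I-T)v|^2\big)\lesssim\Theta\bar\Delta^2.
\end{equation}
With $\varphi_1$ in place of the indicator, the left side equals $\tr\big(T(\Theta I-T)^2\big)$. So the eigenvalues $\lambda_i\geq0$ of $T/\Theta$ satisfy
\[
 \sum_i\lambda_i(1-\lambda_i)^2\lesssim c^2,\qquad\Big|\sum_i\lambda_i-s\Big|\lesssim c.
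\]
Every $\lambda_i$ is thus within $O(c)$ of $0$ or $1$. For $s\notin\Z$ and small $c$, this is impossible. For $s\in\Z$, exactly $s$ of the eigenvalues exceed $1/2$. If $L$ is the span of their eigenvectors, then $\operatorname{dist}(v,L)\leq2|(I-T/\Theta)v|$. Now \eqref{eq:plane} shows that $\beta^2\lesssim\bar\Delta^2/\Theta$.
\end{proof}

\section{Logarithmic polar coordinates}\label{sec:polar}

For a function $G(t,\omega)$ on the cylinder $\R\times S^{d-1}$, let $\hat G_l(\xi)$ be the projection of $\int e^{-i\xi t}G(t,\cdot)\ud t$ on the spherical harmonics of degree $l$. Let $\mathcal L$ be the identity minus the Laplacian of the cylinder. It multiplies $\hat G_l(\xi)$ by $\lx^2:=1+\xi^2+l(l+d-2)$, and the Sobolev norms are
\[
 \|G\|_{H^p}^2:=\sum_{l\geq0}\int_\R\lx^{2p}\|\hat G_l(\xi)\|_2^2\ud\xi.
\]
If $f$ is the density of $\mu$, put $F_x(t,\omega):=e^{qt}f(x+e^t\omega)$. This function and all its derivatives are square integrable. A change of variables, followed by differentiation in $a$, gives
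\begin{equation}\label{eq:polar}
 \mu_{x,e^a}(D\psi)=-\iint\Psi(t-a,\omega)\,\partial_tF_x(t,\omega)\ud t\ud\omega,\qquad\Psi(t,\omega):=e^{st}\psi(e^t\omega).
\end{equation}

\begin{lemma}\label{lem:weak}
There holds $\Sq(\mu)\lesssim\int\|\partial_tF_x\|_{H^{-P}}^2\ud\mu(x)$.
\end{lemma}

\begin{proof}
If $\psi\in C_c^\infty(B(0,9))$, then the norm of $\mathcal L^P\Psi$ in $L^1(\R;L^2(S^{d-1}))$ is $O(\|\psi\|_{C^{2P}})$. Plancherel's theorem in $a$ and the Cauchy--Schwarz inequality on the sphere turn \eqref{eq:polar} into
\[
 \|\mu_{x,r}(D\psi)\|_{L^2(\mathrm dr/r)}\lesssim\|\psi\|_{C^{2P}}\|\partial_tF_x\|_{H^{-P}}.
\]
Fix $\chi\in C_c^\infty(B(0,9))$ equal to one on $B(0,8)$. Every function in the definition of $\Delta$ has an expansion $\sum_{j\in\Z^d}c_j\chi(v)e^{i\pi j\cdot v/9}$ with $|c_j|\lesssim(1+|j|)^{-M}$. Since $M>2P+d$, Minkowski's inequality gives $\|\Delta(x,r)\|_{L^2(\mathrm dr/r)}\lesssim\|\partial_tF_x\|_{H^{-P}}$.
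\end{proof}

The converse holds with a much stronger norm. This self-improvement depends on the positivity of $\mu$, and on averaging over the vertex $x$ with respect to $\mu$ itself.

\begin{proposition}\label{prop:strong}
If $2p>q+2$, then $\int\|\partial_tF_x\|_{H^{-p}}^2\ud\mu(x)\lesssim\Sq(\mu)$.
\end{proposition}

\begin{proof}
\emph{Step 1: comparison of two scales.} Let $y$ be in the support of $\mu$, let $x=y+rw$ with $|w|<3$, and let $\rho=\delta r$ with $0<\delta\leq1/3$. Abbreviate $\Theta_t:=\Theta(y,t)$ and $T_t:=T(y,t)$, and put
\[
 Z=Z(x,y):=\Delta(x,r)+\Delta(y,r)+\bar\Delta(y,\rho)+\int_\rho^r\Delta(y,t)\frac{\ud t}{t}.
\]
By parts (2) and (3) of Lemma~\ref{lem:moments},
\[
 \Theta_r\lesssim\Theta_\rho+Z,\qquad|(\Theta_\rho I-T_\rho)w|\lesssim Z.
\]
In particular,
\begin{equation}\label{eq:thin}
 \Theta_\rho\lesssim Z^2/\Theta_r\qquad\text{whenever}\quad\Theta_\rho\lesssim Z.
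\end{equation}
The claim is that, for all $\psi\in C_c^\infty(B(0,3))$ with $\|\psi\|_{C^M}\lesssim1$,
\begin{equation}\label{eq:twoScales}
 |\mu_{y,\rho}(\delta D\psi-w\cdot\nabla\psi)|^2\lesssim\Theta_\rho Z^2/\Theta_r.
\end{equation}
The left side is $O(\Theta_\rho^2)$, so this follows from \eqref{eq:thin} if $\Theta_\rho\leq Z$. Suppose that $\Theta_\rho>Z$. Then $\Theta_r+\theta(y,4\rho)\lesssim\Theta_\rho$. The vector $g:=\mu_{y,\rho}(\nabla\psi)$ satisfies $|g|\lesssim\Theta_\rho$ and, by Lemma~\ref{lem:moments}(3),
\[
 |T_\rho g|=\big|\mu_{y,\rho}\big(\varphi_1(v)\,v\,(v\cdot g)\big)\big|\lesssim\theta(y,4\rho)\bar\Delta(y,\rho)\lesssim\Theta_\rho Z.
\]
Hence
\[
 \Theta_\rho|w\cdot g|\leq|w\cdot T_\rho g|+|(\Theta_\rho I-T_\rho)w|\,|g|\lesssim\Theta_\rho Z.
\]
Since also $|\mu_{y,\rho}(D\psi)|\lesssim Z$, the left side of \eqref{eq:twoScales} is $O(Z^2)$. This proves the claim.

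\emph{Step 2: localisation of the norm.} Fix a non-zero radial $0\leq\chi\in C_c^\infty(\{1<|v|<2\})$, and let $U_{x,r}$ be the distribution $\psi\mapsto\mu_{x,r}(D(\chi\psi))$ on $\R^d$. Sobolev norms on the cylinder can be localised by the translates of a cut-off in $t$, and they are locally invariant under changes of coordinates. Thus \eqref{eq:polar} gives
\[
 \|\partial_tF_x\|_{H^{-p}}^2\lesssim\int_0^\infty\|U_{x,r}\|_{H^{-p}(\R^d)}^2\frac{\ud r}{r}.
\]
By Plancherel's theorem, $\|U\|_{H^{-p}(\R^d)}^2\lesssim\int_0^{1/3}\delta^{2p-1}\|U*\eta_\delta\|_2^2\ud\delta$. With $\psi_z(v):=\chi(v)\eta((z-v)/\delta)$, it follows that
\begin{equation}\label{eq:localised}
 \|\partial_tF_x\|_{H^{-p}}^2\lesssim\int_0^{1/3}\delta^{2p-2d}\int_0^\infty\int_{|z|<2+\delta}|\mu_{x,r}(D\psi_z)|^2\ud z\frac{\ud r}{r}\frac{\ud\delta}{\delta}.
\end{equation}

\emph{Step 3: a single bump.} Let $B:=B(x+rz,\rho)$, so that $2B\subseteq B(x,3r)$. It will be shown that
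\begin{equation}\label{eq:bump}
 |\mu_{x,r}(D\psi_z)|^2\lesssim\frac{\delta^{2s-2}}{\rho^s}\int_{2B}\frac{Z(x,y)^2}{\Theta(y,r)}\ud\mu(y).
\end{equation}
For any $y\in2B$ one can write $\psi_z((\cdot-x)/r)=\psi((\cdot-y)/\rho)$ with $\psi$ as in Step~1, and then
\[
 \mu_{x,r}(D\psi_z)=\delta^{s-1}\mu_{y,\rho}(\delta D\psi-w\cdot\nabla\psi).
\]
Suppose first that $\Delta(y_0,\rho)<c\Theta(y_0,\rho)$ for some $y_0\in B$, where $c$ is a small constant. By Lemma~\ref{lem:moments}(1), $\theta(y_0,\rho)>0$ and $\Theta(y,\rho)\lesssim\theta(y_0,6\rho)\lesssim\theta(y_0,\rho)$ for all $y\in B(y_0,\rho)$. Averaging \eqref{eq:twoScales} over this ball gives \eqref{eq:bump}.

If there is no such $y_0$, then \eqref{eq:thin} applies at $\mu$-almost every $y\in B$. Now \eqref{eq:bump} follows from the trivial bound
\[
 |\mu_{x,r}(D\psi_z)|^2\lesssim\delta^{2s-2}\Big(\frac{\mu(B)}{\rho^s}\Big)^2\leq\frac{\delta^{2s-2}}{\rho^s}\int_B\Theta(y,\rho)\ud\mu(y).
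\]

\emph{Step 4: summation.} A given $y$ belongs to $2B$ for a set of $z$ of volume $O(\delta^d)$. Since $r^s\Theta(y,r)\geq\mu(B(y,3r))$, it follows from \eqref{eq:bump} that
\[
 \iint|\mu_{x,r}(D\psi_z)|^2\ud z\ud\mu(x)\lesssim\delta^{d+s-2}\iint_{|x-y|<3r}\frac{Z(x,y)^2}{\mu(B(y,3r))}\ud\mu(y)\ud\mu(x).
\]
Each term of $Z$ depends on only one of $x$ and $y$. By \eqref{eq:average} and the Cauchy--Schwarz inequality in $t$, the integral of the right side against $\ud r/r$ is $O(\delta^{d+s-2}\log^2(1/\delta)\Sq(\mu))$. Substitution in \eqref{eq:localised} leaves the factor $\int_0^{1/3}\delta^{2p-q-3}\log^2(1/\delta)\ud\delta$, which is finite.
\end{proof}

\section{An identity and its multiplier}\label{sec:identity}

Let $\Lambda$ be an odd function on $(-1,1)$. For a unit vector $e$, put $K^e(v):=|v|^{-s}\Lambda(e\cdot v/|v|)$. Consider the quadratic expression
\[
 W_x:=\iint\frac1{|y-x|^s}\Big\{K^e(y-z)-\int_0^1K^e(x+t(y-x)-z)\ud t\Big\}\ud\mu(z)\ud\mu(y),\qquad e=\frac{y-x}{|y-x|}.
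\]

\begin{lemma}\label{lem:identity}
If $\Lambda(\tau)=\sum_{j=0}^nc_j\tau^{2j+1}$, then
\[
 \int W_x\ud\mu(x)=\sum_{j=0}^nc_j\|R^{2j+1}\mu\|_{L^2(\mu)}^2.
\]
\end{lemma}

\begin{proof}
All integrals converge absolutely, since $|\cdot|^{-s}*\mu$ is bounded. Interchanging $x$ and $y$ preserves the segment between them and changes the sign of $e$. So the second term in the braces contributes nothing. In the first term,
\[
 |y-x|^{-s}K^e(y-z)=\sum_jc_jR^{2j+1}(y-x)\cdot R^{2j+1}(y-z).\qedhere
\]
\end{proof}

The purpose of the term which integrates to zero is to make $W_x$ nearly positive for each $x$. Put
\[
 g(t,\tau):=(1-2t\tau+t^2)^{-s/2}\Lambda\Big(\frac{t-\tau}{\sqrt{1-2t\tau+t^2}}\Big),\qquad
 H(u,\tau):=g(e^u,\tau)-e^{-u}\int_0^{e^u}g(t,\tau)\ud t.
\]
In the coordinates $y=x+e^t\omega$ and $z=x+e^{t'}\omega'$, the number $W_x$ is the integral of
\[
 H(t-t',\omega\cdot\omega')F_x(t,\omega)F_x(t',\omega')
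\]
over two copies of the cylinder.

For a real number $d'\geq2$, let $\ud\nu_{d'}:=(1-\tau^2)^{(d'-3)/2}\ud\tau$ on $(-1,1)$. Let $P^{d'}_l$ be its orthogonal (Gegenbauer) polynomials, normalised by $P^{d'}_l(1)=1$. Whenever $H\in L^1(\mathrm du\ud\nu_d)$, the theorems of Plancherel and Funk--Hecke give
\begin{equation}\label{eq:spectral}
 W_x=C_d\sum_{l\geq0}\int_\R w_l(\xi)\|(\hat F_x)_l(\xi)\|_2^2\ud\xi,\qquad
 w_l(\xi):=\iint\cos(\xi u)H(u,\tau)P^d_l(\tau)\ud u\ud\nu_d(\tau),
\end{equation}
with $C_d>0$. The function $w$ will be called the \emph{multiplier} of $H$.

Now fix the parameters
\[
 \sigma:=\min\Big\{s,\,3+\Big(\frac3{q+5}\Big)^2\Big\}<4,\qquad k:=s-\sigma,\qquad d':=d-k=\sigma+q,
\]
and the function
\[
 \Lambda_\infty(\tau):=\tau(1-\tau^2)^{-k/2}=\sum_{j\geq0}c_j\tau^{2j+1},\qquad c_j\geq0.
\]
Let $\Lambda_n$ be the sum over $j\leq n$. Denote by $g_n$, $H_n$ and $w^n$ the corresponding objects, for $n\leq\infty$. The effect of this choice is to replace $s$ by $\sigma$ and $d$ by $d'$, because
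\begin{equation}\label{eq:slice}
 g_\infty\ud\nu_d=g_*\ud\nu_{d'},\qquad g_*(t,\tau):=(t-\tau)(1-2t\tau+t^2)^{-(\sigma+1)/2}.
\end{equation}
Since $0<\sigma<d'$ and $0<s<d$, the function $g_n(e^u,\tau)-g_n(0,\tau)1_{u<0}$ belongs to $L^1(\mathrm du\ud\nu_d)$ for every $n\leq\infty$. The passage from $g_n$ to $H_n$ subtracts the convolution with $e^{-u}1_{u>0}$, and it takes $1_{u<0}$ to $-e^{-u}1_{u>0}$. Hence $H_n$ is integrable.

\begin{proposition}\label{prop:positive}
For all $l\geq0$ and $\xi\in\R$, there holds $w_l^\infty(\xi)\gtrsim\xi^2\lx^{-2P}$.
\end{proposition}

\begin{proof}
It suffices to consider $\xi>0$.

\emph{Step 1: change of dimension.} Let $H_*$ be formed from $g_*$, and let $w^*$ be its multiplier with $d'$ in place of $d$. Gegenbauer's connection formula \cite[Lecture 7]{Askey} says that
\[
 P_l^d=\sum_{0\leq j\leq l/2}b_{l,j}P^{d'}_{l-2j},\qquad b_{l,j}\geq0,
\]
since $d'\leq d$. Comparison of the leading coefficients shows that $b_{l,0}\eqsim(1+l)^{-k/2}$. By \eqref{eq:slice}, $w_l^\infty=\sum_jb_{l,j}w^*_{l-2j}$. As $q+5+k/2\leq2P$, it is enough to prove that
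\begin{equation}\label{eq:star}
 w_l^*(\xi)\gtrsim\xi^2\lx^{-q-5}.
\end{equation}

\emph{Step 2: computation of $w^*$.} Let $0<\Re b<\gamma<d'$. Expand $(1-2t\tau+t^2)^{-\gamma/2}$ in powers of $\tau$. The Mellin transform of the $j$th coefficient at $b$ is a beta integral, equal to
\[
 \frac{2^{j-1}}{j!\,\Gamma(\gamma/2)}\Gamma\Big(\frac{j+b}2\Big)\Gamma\Big(\frac{j+\gamma-b}2\Big).
\]
By Rodrigues' formula, $\int\tau^jP_l^{d'}\ud\nu_{d'}$ equals $C\,j!/(2^jm!\,\Gamma(l+m+d'/2))$ if $j=l+2m$ with an integer $m\geq0$, and vanishes otherwise. Here $C>0$ depends only on $d'$. Gauss's formula for ${}_2F_1$ at $1$ sums the series in $m$, and
\[
 \iint\frac{t^{b-1}P_l^{d'}(\tau)}{(1-2t\tau+t^2)^{\gamma/2}}\ud t\ud\nu_{d'}(\tau)
 =\frac{C\,\Gamma(\frac{d'-\gamma}2)}{2\Gamma(\frac\gamma2)}\cdot
 \frac{\Gamma(\frac{l+b}2)\Gamma(\frac{l+\gamma-b}2)}{\Gamma(\frac{l+d'-b}2)\Gamma(\frac{l+d'-\gamma+b}2)}.
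\]
The termwise integration is justified by the integrable majorant $t^{\Re b-1}(1-2t|\tau|+t^2)^{-\gamma/2}$.

Take $\gamma=\sigma-1$ and $b=z-1$. Since $g_*=-\gamma^{-1}\partial_t(1-2t\tau+t^2)^{-\gamma/2}$, integration by parts gives
\[
 \iint t^{z-1}g_*P_l^{d'}\ud t\ud\nu_{d'}=C'(z-1)J_l(z),\qquad
 J_l(z):=\frac{\Gamma(\frac{l-1+z}2)\Gamma(\frac{l+\sigma-z}2)}{\Gamma(\frac{l+d'+1-z}2)\Gamma(\frac{l+d'-\sigma+z}2)},
\]
where $C'=C\,\Gamma(\frac{d'-\sigma+1}2)/(4\Gamma(\frac{\sigma+1}2))$. For fixed $d'$, this is obtained first for $1<\Re z<\sigma<d'$. Both sides are analytic in $(z,\sigma)$ on $0<\Re z<\Re\sigma<d'$, so it holds there too. For $0<\Re z<\min(1,\sigma)$, the passage from $g_*$ to $H_*$ multiplies the Mellin transform by $z/(z-1)$. Letting $z\to-i\xi$, one obtains
\[
 w_l^*(\xi)=C'\Re\big(-i\xi J_l(-i\xi)\big)=C'\xi\,|J_l(-i\xi)|\sin\Phi,\qquad\Phi:=\arg J_l(-i\xi).
\]
Stirling's formula shows that $|J_l(-i\xi)|\gtrsim\lx^{-q-1}$.

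\emph{Step 3: the phase.} The derivative of $x\mapsto\arg\Gamma((x+i\xi)/2)$ is
\[
 a(x):=\sum_{m\geq0}\frac{\xi}{(x+2m)^2+\xi^2}.
\]
Hence one can take
\[
 \Phi=\int_{l-1}^{l+\sigma}a-\int_{l+q}^{l+q+\sigma+1}a
 =\sum_{m\geq0}\int_0^{\sigma+1}\!\!\int_0^{q+1}\phi(l-1+2m+t+t')\ud t'\ud t,
\]
where $\phi(x):=2\xi x/(x^2+\xi^2)^2$. Every term of the sum is non-negative. This needs comment only for $l=m=0$. In that case $\phi$ is odd, and the density of $t+t'-1$ is symmetric and unimodal about $(\sigma+q)/2>0$, so it is at least as large at $x>0$ as at $-x$. The term $m=1$ gives $\Phi\gtrsim\xi\lx^{-4}$.

In the other direction,
\[
 \int_{l-1}^{l+3}a=\arg(l-1+i\xi)+\arg(l+1+i\xi)\leq\pi.
\]
The function $a$ is positive, it decreases on $(0,\infty)$, and $a(l+3)\leq(\frac{q+5}3)^2a(l+q+5)$. By the choice of $\sigma$,
\[
 \pi-\Phi\geq(\sigma+1)a(l+q+5)-(\sigma-3)_+a(l+3)\geq\sigma a(l+q+5)\gtrsim\xi\lx^{-2}.
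\]
Thus $\sin\Phi\gtrsim\xi\lx^{-4}$, and \eqref{eq:star} follows.
\end{proof}

\section{Removing the singularity}\label{sec:poly}

If $k=0$, then $\Lambda_\infty$ is already a polynomial. In this section $k>0$, so that $3<\sigma<4$. The point of having $\sigma>3$ is that
\[
 \alpha:=d-1-k=q+\sigma-1>q+2,
\]
which is the range of Proposition~\ref{prop:strong}. Fix $p$ with $q+2<2p<\alpha$.

\begin{lemma}\label{lem:split}
For $n\leq\infty$, there is a splitting $w_l^n(\xi)=v_l^n(\xi)+\xi^2\kappa_l^n(\xi)$ with the following properties.
\begin{enumerate}
\item $v^n_l\geq0$. If $l$ is even, then $v^n_l=0$, and if $l$ is odd, then $v_l^\infty>0$.
\item $|\kappa_l^n(\xi)|\lesssim\lx^{-\alpha}$ uniformly in $n$.
\item $v^n\to v^\infty$ and $\kappa^n\to\kappa^\infty$ uniformly as $n\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The index $n$ is suppressed, and all estimates are uniform in it. Write $\Lambda(\tau)=\tau\lambda(1-\tau^2)$. Thus $\lambda(X)$ is $X^{-k/2}=\sum_jc_j(1-X)^j$ or one of its partial sums. Put
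\[
 G(X):=\frac12\int_0^1\lambda(XY)Y^{(s-3)/2}\ud Y,\qquad\text{so that}\qquad(s-1)G+2XG'=\lambda.
\]
Since $c_j\geq0$, each derivative of $\lambda$ is dominated by that of $X^{-k/2}$. Hence
\begin{equation}\label{eq:symbol}
 |\lambda^{(i)}(X)|+|G^{(i)}(X)|\leq C_iX^{-k/2-i},\qquad0<X\leq1.
\end{equation}
Differentiation shows that $g=\partial_tb$ and $H=\partial_uh$, where
\[
 b(t,\tau):=-(1-2t\tau+t^2)^{(1-s)/2}G\Big(\frac{1-\tau^2}{1-2t\tau+t^2}\Big),\qquad
 h(u,\tau):=\frac{b(e^u,\tau)-b(0,\tau)}{e^u}.
\]
Note that $h(-\infty,\tau)=g(0,\tau)=-\Lambda(\tau)$. Define an odd and an even function of $u$ by
\[
 m(u,\tau):=h(u,\tau)-h(-u,\tau)-\Lambda(\tau)\tanh u,\qquad V(u,\tau):=\frac12\int_{|u|}^\infty m(t,\tau)\ud t.
\]
The even part of $H$ is then
\[
 \tfrac12\Lambda(\tau)\cosh^{-2}u-\partial_u^2V(u,\tau).
\]
Let $v$ be the multiplier of the first term and $\kappa$ that of $V$. The Fourier transform of $\cosh^{-2}$ is positive. Together with $c_j>0$ and the moments of $P_l^d$ recalled above, this gives (1).

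It remains to estimate $V$. Write $\tau=\cos\vartheta$ and $\varrho:=\sin\vartheta$, where $0<\vartheta<\pi$. Let the notation $f=O^*(Y)$ mean that $\varrho^{i+j}|\partial_u^i\partial_\vartheta^jf|\leq C_{ij}Y$ for all $i,j\geq0$. By \eqref{eq:symbol} and the chain rule, $G(X)$ and $\lambda(X)$ are $O^*(X^{-k/2})$ for any function $X$ with values in $(0,1]$ and $X=O^*(X)$. In particular, $\Lambda(\tau)$ and $b(0,\tau)$ are $O^*(\varrho^{-k})$. The claim is that
\begin{equation}\label{eq:m}
 m=O^*\big(\varrho^{-k}e^{-|u|}\min(1,|u|+\vartheta)^{2-\sigma}\big).
\end{equation}

For $u\geq1$, one has $b(e^u,\tau)=O^*(\varrho^{-k}e^{(1-\sigma)u})$, so that $h=O^*(\varrho^{-k}e^{-u})$. On $0\leq t\leq1/e$, all $t$-derivatives of $b$ are $O^*(\varrho^{-k})$. So Taylor's formula gives $h+\Lambda=O^*(\varrho^{-k}e^u)$ for $u\leq-1$. This proves \eqref{eq:m} for $|u|\geq1$.

For $|u|\leq1$, only the term $e^{-u}b(e^u,\tau)$ of $h$ needs attention. The function $\zeta:=2\cosh u-2\tau$ is even in $u$, and it satisfies $\zeta\eqsim(|u|+\vartheta)^2$ and $\zeta=O^*(\zeta)$. There holds
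\[
 e^{-u}b(e^u,\tau)=-\zeta^{(1-s)/2}\,\Xi(u,\varrho^2/\zeta),\qquad\Xi(u,X):=e^{-(s+1)u/2}G(e^{-u}X),
\]
and $e^{|u|}\varrho^2/\zeta\leq1$. The contribution of this term to $m$ is therefore
\[
 -u\,\zeta^{(1-s)/2}\int_{-1}^1(\partial_1\Xi)(tu,\varrho^2/\zeta)\ud t
 =O^*\big(\zeta^{(2-s)/2}(\varrho^2/\zeta)^{-k/2}\big)=O^*\big(\varrho^{-k}\zeta^{(2-\sigma)/2}\big).
\]
This completes the proof of \eqref{eq:m}.

Since $\sigma>3$ and $\varrho\leq\min(1,|u|+\vartheta)$, it follows that
\[
 V=O^*\big(\varrho^{-k}e^{-|u|}(1+|u|^{3-\sigma})\big).
\]
The factor depending on $u$ is integrable because $\sigma<4$. Split $V=\sum_{j\geq0}V_j$ by a smooth partition of unity in $\varrho$, with $\varrho\eqsim2^{-j}$ on the support of $V_j$. Recall that $\ud\nu_d=\varrho^{d-2}\ud\vartheta$, and that $\mathcal L=1-\partial_u^2-\partial_\vartheta^2-(d-2)\cot\vartheta\,\partial_\vartheta$ on functions of $(u,\vartheta)$. Thus $\|\mathcal L^iV_j\|_1\leq C_i2^{(2i-\alpha)j}$. Using this with $i=0$ and $i=d$, one gets
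\[
 |\kappa_l(\xi)|\lesssim\sum_{j\geq0}2^{-\alpha j}\min\big\{1,(2^j/\lx)^{2d}\big\}\lesssim\lx^{-\alpha}.
\]
This is (2). Finally, $\Lambda$ and $V$ converge in $L^1$ as $n\to\infty$ by dominated convergence, which gives (3).
\end{proof}

\begin{proposition}\label{prop:poly}
There is $c>0$ such that, for every $\delta>0$, some finite $n$ satisfies
\[
 w_l^n(\xi)\geq c\,\xi^2\lx^{-2P}-\delta\,\xi^2\lx^{-2p}\qquad\text{for all }l\text{ and }\xi.
\]
\end{proposition}

\begin{proof}
Let $2c$ be the constant of Proposition~\ref{prop:positive}. By Lemma~\ref{lem:split}, $w_l^n(\xi)\geq-C\xi^2\lx^{-\alpha}$ for all $n$. Since $2p<\alpha\leq2P$, the claim holds for all $n$ when $\lx>L$, where $L$ depends on $\delta$.

On the compact set $\lx\leq L$, one has $w^n\geq w^\infty/2$ for large $n$. For even $l$, this is because $w_l^n/\xi^2=\kappa_l^n$ converges uniformly to a function which is bounded away from zero there. For odd $l$, the function $w_l^n$ itself converges uniformly to $w_l^\infty$. The limit is continuous and strictly positive, at $\xi=0$ by Lemma~\ref{lem:split}(1).
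\end{proof}

\section{The characterisation}\label{sec:main}

The preceding estimates now combine to give the main result.

\begin{theorem}\label{thm:main}
For every $0<s<d$, there is an odd number $N=N(s,d)$ with the following properties. Every compactly supported measure $\mu$ having $s$-growth with constant one satisfies
\begin{equation}\label{eq:main}
 \sup_{\eps>0}\|R^N_\eps\mu\|_{L^2(\mu)}^2+\|\mu\|\eqsim\E(\mu)+\|\mu\|.
\end{equation}
For every measure $\mu$ with $s$-growth, the following conditions are equivalent.
\begin{enumerate}
\item $R^N$ is bounded on $L^2(\mu)$.
\item $\mu$ satisfies the energy condition.
\item Every standard kernel is bounded on $L^2(\mu)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let first $\mu$ be smooth and $k>0$. Take $n$ from Proposition~\ref{prop:poly} and $N:=2n+1$. Lemma~\ref{lem:identity} and \eqref{eq:spectral} give
\[
 c\int\|\partial_tF_x\|_{H^{-P}}^2\ud\mu(x)-\delta\int\|\partial_tF_x\|_{H^{-p}}^2\ud\mu(x)
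 \leq C_n\|R^N\mu\|_{L^2(\mu)}^2.
\]
By Lemma~\ref{lem:weak} and Proposition~\ref{prop:strong}, the left side is at least $(c'-C\delta)\Sq(\mu)$, where $c'>0$ and $C$ depend only on $s$ and $d$. Fix $\delta:=c'/(2C)$; this determines $N$. Together with Proposition~\ref{prop:energy}, it follows that
\begin{equation}\label{eq:smooth}
 \E(\mu)\lesssim\Sq(\mu)\lesssim\|R^N\mu\|_{L^2(\mu)}^2\qquad\text{for all smooth }\mu.
\end{equation}
If $k=0$, the same holds with $N=1$, directly by Proposition~\ref{prop:positive} and with no error term. Now \eqref{eq:main} follows from Lemma~\ref{lem:smoothing} in one direction and from Proposition~\ref{prop:known}(1) in the other.

For the equivalences, multiply $\mu$ by a constant so that its growth constant is one.

$(1)\Rightarrow(2)$. Apply \eqref{eq:main} to $\mu|_Q$.

$(2)\Rightarrow(3)$. Proposition~\ref{prop:known}(1) gives $\int_Q|K_\eps(1_Q\mu)|^2\ud\mu\leq C\mu(Q)$ for all cubes $Q$ and all $\eps>0$. By the non-homogeneous $T1$ theorem \cite{NTV} (see also \cite[Chapter 9]{Tolsa:book}), this testing condition implies the boundedness of an odd kernel with respect to a measure with $s$-growth.

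$(3)\Rightarrow(1)$ is trivial.
\end{proof}

Changing the truncation from $|x-y|>\eps$ to $|A(x-y)|>\eps$, where $A\in GL(d,\R)$, adds a uniformly bounded operator when $\mu$ has $s$-growth. Hence condition (3), and with it the energy condition, is invariant under linear maps. For the same reason, $R^1$ is bounded on $L^2(A_\#\mu)$ if and only if the kernel $x/|Ax|^{s+1}$ is bounded on $L^2(\mu)$.

\begin{lemma}\label{lem:finite}
There is $m=m(s,d)$ such that every set $\mathcal G\subseteq GL(d,\R)$ of positive outer Lebesgue measure contains matrices $A_1,\ldots,A_m$ with the following property. If $\mu$ has $s$-growth and $R^1$ is bounded on $L^2((A_i)_\#\mu)$ for every $i$, then $\mu$ satisfies the energy condition.
\end{lemma}

\begin{proof}
The set $\mathcal P:=\{A^TA:A\in\mathcal G\}$ has positive outer measure in the space of symmetric matrices, because $A\mapsto A^TA$ is a submersion. So it contains a point $A_0^TA_0$ of outer density one. Replacing $\mu$ by $(A_0)_\#\mu$ and $\mathcal G$ by $\mathcal GA_0^{-1}$, one may assume that $A_0=I$.

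Let $N=2n+1$, and let $m$ be the dimension of the space of polynomials of degree at most $n$ in a symmetric matrix. Choose symmetric $B_1,\ldots,B_m$ so that such a polynomial is determined by its values at these points. By the density, there are $B_i(t)\to B_i$ as $t\downarrow0$ with $I+tB_i(t)\in\mathcal P$. If $A^TA=I+tB$, then
\[
 \frac{x}{|Ax|^{s+1}}=\sum_{j=0}^n\binom{-(s+1)/2}{j}t^j\frac{x\,(x\cdot Bx)^j}{|x|^{s+1+2j}}+O(t^{n+1})
\]
in the norm of standard kernels, uniformly for bounded $B$. The coefficients of degree $n$ in $B$ include every component of $R^N$, multiplied by $t^n$ and a non-zero constant. Interpolation at the points $B_i(t)$ therefore gives
\[
 R^N=K'+K'',\qquad\|K''\|=O(t),
\]
where the components of $K'$ are linear combinations of those of $x/|A_ix|^{s+1}$, with $A_i\in\mathcal G$ and $A_i^TA_i=I+tB_i(t)$.

Let $\mu$ be as in the statement, with growth constant one, and let $\nu:=\mu|_Q$. The kernel $K'$ is bounded on $L^2(\mu)$. Apply \eqref{eq:smooth} to $\nu^\eps$, and use Lemma~\ref{lem:smoothing} for $K'$ and Proposition~\ref{prop:known}(1) for $K''$. This gives
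\[
 \E(\nu^\eps)\leq C_{\mu,t}\|\nu\|+Ct^2\E(\nu^\eps),
\]
where $C$ does not depend on $\mu$ or $t$. Fix $t$ so that $Ct^2\leq1/2$. The last term is finite and can be absorbed. Letting $\eps\to0$ gives $\E(\mu|_Q)\leq2C_{\mu,t}\,\mu(Q)$.
\end{proof}

The next statement follows at once from Theorem~\ref{thm:main} and Lemma~\ref{lem:finite}.

\begin{theorem}\label{thm:generic}
Let $0<s<d$, and let $\mu$ have $s$-growth. If $\mu$ satisfies the energy condition, then the Riesz kernel $x/|x|^{s+1}$ is bounded on $L^2(A_\#\mu)$ for every $A\in GL(d,\R)$. Otherwise it is unbounded on $L^2(A_\#\mu)$ for almost every $A\in GL(d,\R)$.
\end{theorem}

The Riesz capacity $\gamma_s(E)$ of a compact set $E$ is the supremum of $|\langle U,1\rangle|$ over the distributions $U$ supported on $E$ with $\|R^1*U\|_\infty\leq1$. For $s=d-1$, its null sets are the removable sets for Lipschitz harmonic functions. By Prat's extension \cite{Prat} of the theorem of Tolsa \cite{Tolsa:Painleve}, one has $\gamma_s(E)>0$ if and only if $E$ supports a non-zero measure $\mu$ with $s$-growth such that $R^1$ is bounded on $L^2(\mu)$.

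\begin{corollary}\label{cor:capacity}
Let $0<s<d$, and let $E\subset\R^d$ be compact with $\Hs(E)<\infty$. If $s$ is an integer and $E$ has an $s$-rectifiable subset of positive measure, then $\gamma_s(AE)>0$ for every $A\in GL(d,\R)$. In all other cases, $\gamma_s(AE)=0$ for almost every $A\in GL(d,\R)$.
\end{corollary}

\begin{proof}
The first claim follows from the classical boundedness of the Riesz transform on Lipschitz graphs \cite{DS}.

Suppose that $\gamma_s(AE)>0$ for a set of $A$ of positive outer measure. For each such $A$, there is a non-zero measure on $E$ with $s$-growth for which $x/|Ax|^{s+1}$ is bounded. By the growth, it has a density with respect to $\Hs|_E$. Let $E_A$ be a set of positive measure on which this density is bounded away from zero. Then $\Hs|_{E_A}$ has $s$-growth, and the kernel is bounded on $L^2(\Hs|_{E_A})$.

Since $L^1(\Hs|_E)$ is separable, there is a countable family of sets $F\subseteq E$ such that every $E_A$ satisfies $\Hs(F\setminus E_A)<\Hs(F)/m$ for some member $F$. One $F$ serves for a set $\mathcal G$ of positive outer measure. Choose $A_1,\ldots,A_m\in\mathcal G$ by Lemma~\ref{lem:finite}. The set $E':=\bigcap_iE_{A_i}$ has positive measure, and the lemma shows that $\E(\Hs|_{E'})<\infty$.

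The measure $\Hs|_{E'}$ has positive upper density almost everywhere \cite[Theorem 6.2]{Mattila}. By Proposition~\ref{prop:known}(2), $s$ is an integer and $E'$ is rectifiable.
\end{proof}

\end{document}
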